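# Morel's conjecture on $\mathbb A^1$-connected components for smooth projective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morel conjectured that the sheaf $\pi_0^{\mathbb A^1}$ of $\mathbb A^1$-connected components is always $\mathbb A^1$-invariant. Ayoub disproved this for general motivic spaces, which left the case of varieties. We show that over every field the conjecture fails for a smooth projective threefold. Over $\mathbb C$ this dimension is the least possible. In the other direction, we prove the conjecture for all smooth projective separably rationally connected varieties over perfect fields, and compute the stalks of $\pi_0^{\mathbb A^1}$. Finally, we show that a complex variety of dimension at least four is rationally connected if and only if all its smooth projective models satisfy the conjecture.

## 1. Introduction

Motivic spaces are defined by two conditions, Nisnevich descent and $\mathbb A^1$-invariance. Enforcing either one can destroy the other. Raptis and Strunk [RS] studied this interaction: they gave a detailed proof that motivic spaces do not form a topos, and identified pullbacks that motivic localization preserves.

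A basic question about the interaction is whether the homotopy sheaves of a motivic space are still $\mathbb A^1$-invariant. Over a perfect field, Morel proved that they are in positive degrees. He conjectured the same for $\pi_0^{\mathbb A^1}$ [Mo, Conjecture 1.12]. We say that $X$ *satisfies Morel's conjecture* if $\pi_0^{\mathbb A^1}(X)$ is $\mathbb A^1$-invariant.

### Previous results

Ayoub [Ay2] constructed motivic spaces that violate the conjecture, building on his counterexample to the connectivity conjecture over a base [Ay1]. To my knowledge, no variety was known to violate it. The conjecture is immediate for $\mathbb A^1$-rigid and for $\mathbb A^1$-connected varieties. The known cases also include:

- $H$-groups and their principal homogeneous spaces [Ch], and smooth toric varieties [We];
- smooth projective surfaces over algebraically closed fields of characteristic zero [BHS, BS];
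- smooth affine complex surfaces [CMR];
- blow-ups of a $\mathbb P^1$-bundle over a non-uniruled surface along a section over a *smooth* curve [Pa].

Let $\mathcal S(X)$ be the sheaf of *naive* components: the Nisnevich sheafification of $U\mapsto X(U)/\!\sim$, where $\sim$ is generated by homotopies $U\times\mathbb A^1\to X$. For proper $X$, the sheaves $\mathcal S(X)$ and $\pi_0^{\mathbb A^1}(X)$ have the same value on a finitely generated separable field extension $\kappa$, namely the set $X(\kappa)/\mathrm R$ of R-equivalence classes [AM].

Asok and Morel conjectured that the two sheaves agree, and that $\pi_0^{\mathbb A^1}$ is a birational invariant of smooth proper varieties. Both statements are false in general [BHS]. Balwe and Rani [BR] proved $\mathcal S(X)=*$ for smooth proper retract rational varieties over infinite fields.

### New results

**Theorem A.** *Let $k$ be any field and $B$ a smooth projective non-uniruled surface over $k$. Let $\Gamma\subset B\times\mathbb P^1$ be a smooth connected closed curve that maps birationally onto its image in $B$. Suppose that, for some $o\in B(k)$, the curve $\Gamma$ meets $\{o\}\times\mathbb P^1$ in a single point, that this point is rational, and that the two curves are tangent there. Then*
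$$X=\mathrm{Bl}_\Gamma(B\times\mathbb P^1)$$
*does not satisfy Morel's conjecture.*

*Such threefolds exist over every field. Over every field the conjecture also fails for a smooth affine rational fourfold.*

By [BHS, BS], there is no smooth projective counterexample of smaller dimension over an algebraically closed field of characteristic zero.

**Theorem B.**

1. *Let $A$ be a noetherian henselian local ring with residue field $\kappa$. Let $X$ be a smooth projective $A$-scheme whose geometric closed fibre is separably rationally connected of dimension $n$. Then any two points of $X(A)$ with the same image in $X(\kappa)$ are joined by a chain of $n$ homotopies $\mathbb A^1_A\to X$.*

2. *Let $X$ be a smooth projective separably rationally connected variety over a perfect field. Then $X$ satisfies Morel's conjecture, and $\mathcal S(X)\cong\pi_0^{\mathbb A^1}(X)$. For every point $u$ of a smooth scheme $U$, reduction gives a bijection*
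$$\pi_0^{\mathbb A^1}(X)(\mathcal O^h_{U,u})\;\cong\;X(k(u))/\mathrm R .$$

In characteristic zero, part (2) applies to every smooth Fano variety. The next theorem shows that rational connectedness is the exact dividing line among birational classes.

**Theorem C.** *Let $k$ be an uncountable algebraically closed field of characteristic zero, and $Y$ a smooth projective $k$-variety of dimension at least $4$. The following are equivalent.*

1. *$Y$ is rationally connected.*
2. *Every smooth projective variety birational to $Y$ satisfies Morel's conjecture.*
3. *Every birational morphism between smooth projective varieties birational to $Y$ induces an isomorphism on $\pi_0^{\mathbb A^1}$.*

In characteristic zero we also extend the theorem of Balwe and Rani to all $\mathbb A^1$-connected smooth projective varieties.

**Corollary D.** *Over a field of characteristic zero, every $\mathbb A^1$-connected smooth projective variety $X$ has $\mathcal S(X)=*$.*

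### Ideas and credit

In Theorem A the image of $\Gamma$ in $B$ has a cusp. The additive group in the Picard group of a cuspidal curve detects a nonconstant homotopy in $\pi_0^{\mathbb A^1}(X)$. Working over a rigid base and looking for an additive group there are ideas of Ayoub [Ay1, Ay2]. The homotopy is a "ghost homotopy" in the sense of [BHS]. The rigidity of exceptional divisors under homotopies (Lemma 2.2) is modelled on [BS, §3].

Theorem B uses combs with Galois-conjugate teeth, following Kollár [K2]. He proved that R-equivalence classes specialize bijectively over a henselian discrete valuation ring. That result concerns rational curves over the fraction field, whereas we need homotopies over the ring itself, in any dimension. The new ingredient is a degeneration of $\mathbb P^1$ to a *doubled* comb, whose total space receives a suitable map from $\mathbb A^2$.

## 2. Isolating a part of $\pi_0^{\mathbb A^1}$

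Varieties are geometrically integral. Let $S$ be a smooth $k$-scheme. A *sheaf over $S$* is a Nisnevich sheaf of sets on the category $\mathrm{Sm}_S$ of smooth separated $S$-schemes of finite type. We identify an $S$-scheme with the sheaf it represents. For a $k$-scheme $X$, we write $X|_S$ for the sheaf $U\mapsto\mathrm{Hom}_k(U,X)$ over $S$.

Motivic localization is $L_{\rm mot}=\operatorname{colim}_n(L_{\rm Nis}\,\mathrm{Sing})^n$. The sheaf $\pi_0^{\mathbb A^1}(\mathcal F)$ is the sheafification of $U\mapsto\pi_0(L_{\rm mot}\mathcal F(U))$. We use three standard facts.

- The map $\mathcal F\to\pi_0^{\mathbb A^1}(\mathcal F)$ is an epimorphism [MV, §2, Corollary 3.22], and it factors through $\mathcal S(\mathcal F)$.
- A map from $\mathcal F$ to an $\mathbb A^1$-invariant Nisnevich sheaf of spaces factors through $L_{\rm mot}\mathcal F$.
- Restriction from $\mathrm{Sm}_k$ to $\mathrm{Sm}_S$ commutes with $L_{\rm Nis}$ and $\mathrm{Sing}$, hence with $\pi_0^{\mathbb A^1}$.

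A section over $U\times\mathbb A^1$ is *constant* if it is the pullback of its restriction to $U\times\{0\}$. A sheaf is $\mathbb A^1$-invariant exactly when all such sections are constant.

Call a subsheaf $\mathcal F'\subset\mathcal F$ **isolated** if $\pi_0^{\mathbb A^1}(\mathcal F')\to\pi_0^{\mathbb A^1}(\mathcal F)$ is injective. This relation is transitive. If it holds, nonconstant sections of $\pi_0^{\mathbb A^1}(\mathcal F')$ remain nonconstant in $\pi_0^{\mathbb A^1}(\mathcal F)$.

The first lemma is a case of the exactness of motivic localization over an $\mathbb A^1$-local base [RS, §4.4]. We include the proof.

**Lemma 2.1.** *Let $\mathcal F\to\mathcal G$ be a map of sheaves over $S$, with $\mathcal G$ $\mathbb A^1$-invariant. For every $g\in\mathcal G(S)$, the fibre $\mathcal F_g$ is isolated in $\mathcal F$.*

*Proof.* The simplicial set $\mathcal G(U\times\Delta^\bullet)$ is constant. So, on presheaves of spaces over $\mathcal G$, the functor $\mathrm{Sing}$ commutes with taking the fibre over $g$. The same holds for $L_{\rm Nis}$ and for filtered colimits, which are left exact.

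Hence $L_{\rm mot}(\mathcal F_g)(U)$ is a fibre of the map from $L_{\rm mot}\mathcal F(U)$ to the set $\mathcal G(U)$. It is therefore a union of connected components of $L_{\rm mot}\mathcal F(U)$. Sheafification preserves injections. ∎

**Lemma 2.2.** *Let $Y$ be an $S$-scheme and $W\subset Y$ a locally principal closed subscheme lying over a nowhere dense closed subset $D\subset S$. Then $Y\setminus W$ is isolated in $Y$.*

*Proof.* For $U\in\mathrm{Sm}_S$, the preimage $U_D$ of $D$ is nowhere dense in the regular scheme $U$. Let $\mathcal G(U)$ be the set of effective Cartier divisors on $U$ supported in $U_D$. Such divisors pull back along all morphisms of $\mathrm{Sm}_S$, and they form a sheaf.

The irreducible components of $U_D\times\mathbb A^1$ are the products of those of $U_D$ with $\mathbb A^1$. So $\mathcal G$ is $\mathbb A^1$-invariant. The map $Y\to\mathcal G$, $f\mapsto f^{-1}(W)$, has fibre $Y\setminus W$ over the zero divisor. Apply Lemma 2.1. ∎

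Let $Z$ be a projective $k$-variety with a fixed polarization. For $d\ge1$, let $Z_d$ be the closure of the image of the evaluation map $\mathbb P^1\times\mathrm{Hom}_d(\mathbb P^1,Z)\to Z$, where $\mathrm{Hom}_d$ parametrizes morphisms of degree $d$. The variety $Z$ is non-uniruled exactly when $Z_d\neq Z$ for all $d$.

**Lemma 2.3.** *Let $X\to Z$ and $g\colon S\to Z$ be morphisms, with $S$ smooth and connected. Suppose that $g(S)$ is contained in no $Z_d$. Then $X\times_ZS$ is isolated in $X|_S$.*

*Proof.* For a smooth connected $U$, call a morphism $U\to Z$ *special* if its image lies in some $Z_d$. This depends only on the image of the generic point, and pullbacks of special morphisms are special. Put
$$\mathcal G(U)=\{\text{non-special morphisms }U\to Z\}\sqcup\{*\},$$
where a pullback that becomes special is replaced by $*$. Extend $\mathcal G$ to disconnected $U$ by taking products.

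In a cover of a connected $U$ by nonempty connected étale $U$-schemes, all pairwise fibre products are nonempty. So a compatible family of sections either consists entirely of $*$, or consists of non-special morphisms, which glue. Thus $\mathcal G$ is a sheaf.

Suppose $f\colon U\times\mathbb A^1\to Z$ does not factor through $U$. Then $f$ is nonconstant on $\mathbb A^1_{k(U)}$ and extends to a nonconstant map on $\mathbb P^1_{k(U)}$. So $f$ is special. This shows that $\mathcal G$ is $\mathbb A^1$-invariant.

For nonempty connected $U\in\mathrm{Sm}_S$, the composite $U\to S\to Z$ is non-special. Hence the fibre of $X|_S\to\mathcal G|_S$ over $g$ is $X\times_ZS$. Apply Lemma 2.1. ∎

## 3. The counterexamples

### 3.1. The local construction

Use coordinates $[X_0:X_1]$ on $\mathbb P^1$, and put $s=X_1/X_0$. A **cuspidal datum** consists of a smooth connected surface $S$, a point $o\in S(k)$, and a smooth closed curve $\Gamma\subset S\times\mathbb P^1$ contained in $\{X_0\ne0\}$, such that:

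- the fibre $\Gamma_o$ is $\operatorname{Spec}k[s]/(s^m)$ for some $m\ge2$;
- $\Gamma\to S$ is a closed immersion over $S\setminus\{o\}$.

The *standard example* is
$$\Gamma=\{x=s^2,\ y=s^3\},$$
where $(x,y)\colon S\to\mathbb A^2$ is étale and $o$ is the only preimage of the origin.

Fix a cuspidal datum and consider the $S$-scheme
$$M=(S\times\mathbb P^1)\setminus\Gamma .$$

**Lemma 3.1.** *If $U$ is smooth over $S\setminus\{o\}$, any two sections $a,b\in M(U)$ have the same image in $\pi_0^{\mathbb A^1}(M)(U)$.*

*Proof.* We work Zariski locally near a point $u\in U$, with image $p\in S$.

If $p$ is not in the image of $\Gamma$, then $M=S\times\mathbb P^1$ near $p$. Each section locally lands in one of the two standard affine charts, so it is homotopic to $[1:1]$.

Otherwise $\Gamma\to S$ is a closed immersion near $p$. So the function $s$ on $\Gamma$ lifts to a function $\tilde s$ on a neighbourhood of $p$. Over this neighbourhood, $\{X_1\neq\tilde sX_0\}$ is a relative affine line. It is open in $M$ and contains the whole fibre $M_p$. Near $u$ both sections land in it, and a linear homotopy joins them. ∎

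Put $z=X_0/X_1$, and identify $S\times\mathbb A^1_z$ with $\{X_1\neq0\}\subset S\times\mathbb P^1$. Since $\Gamma_o$ lies at $z=\infty$, the open sets
$$V_1=(S\times\mathbb A^1_z)\setminus\Gamma,\qquad V_2=(S\setminus\{o\})\times\mathbb A^1_z$$
cover $S\times\mathbb A^1_z$. Map $V_1$ to $M$ by the inclusion. Map $V_2$ to $M$ by the constant section $[0:1]$. By Lemma 3.1, the two classes glue to a section
$$h\in\pi_0^{\mathbb A^1}(M)(S\times\mathbb A^1).$$

To detect $h$ we use a relative Picard groupoid. For $U\in\mathrm{Sm}_S$, write $U_\Gamma=U\times_S\Gamma$. Let $\mathcal P(U)$ be the groupoid of pairs $(\mathcal L,\lambda)$, where $\mathcal L$ is a line bundle on $U$ and $\lambda$ is a nowhere vanishing section of its pullback to $U_\Gamma$.

Thus $\mathcal P(U)$ is the homotopy fibre of the map of Picard groupoids $\mathbf{Pic}(U)\to\mathbf{Pic}(U_\Gamma)$. Picard groupoids satisfy descent. They are $\mathbb A^1$-invariant on regular schemes, because units and Picard groups are. Both $U$ and $U_\Gamma$ are smooth over $k$. Therefore **$\mathcal P$ is an $\mathbb A^1$-invariant Nisnevich sheaf of spaces.**

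On $\Gamma\times\mathbb P^1$, consider the section $X_1-sX_0$ of $\mathcal O(1)$, where $s$ now denotes the function on $\Gamma$. Its zero locus maps onto $\Gamma\subset S\times\mathbb P^1$. So it vanishes nowhere on $M\times_S\Gamma$, and we obtain a map
$$\theta=(\mathcal O(1),\,X_1-sX_0)\colon M\longrightarrow\mathcal P .$$

**Proposition 3.2.** *Suppose that $\theta$ factors, up to isomorphism, as $M\to\mathcal F\to\mathcal P$ for a sheaf $\mathcal F$ over $S$. Then the image of $h$ in $\pi_0^{\mathbb A^1}(\mathcal F)(S\times\mathbb A^1)$ is nonconstant. In particular, $h$ is nonconstant.*

*Proof.* Let $\mathcal A$ be the sheaf $U\mapsto\mathcal O(U_o)$, where $U_o$ is the fibre over $o$. We define a map $c\colon\mathcal P\to\mathcal A$.

Given $(\mathcal L,\lambda)$, choose a generator $\ell$ of $\mathcal L$ locally on $U$. Write $\lambda=\mu\ell$, with $\mu$ a unit on $U_\Gamma$. Restrict $\mu$ to $U_o\times\operatorname{Spec}k[s]/(s^2)$, where it takes the form $\mu_0+\mu_1s$. Set
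$$c(\mathcal L,\lambda)=\mu_1/\mu_0 .$$
Changing $\ell$ multiplies $\mu_0$ and $\mu_1$ by the same unit of $U_o$. So these local functions glue. The result depends only on the isomorphism class of $(\mathcal L,\lambda)$ and is compatible with pullback.

The map $\mathcal F\to\mathcal P$ factors through $L_{\rm mot}\mathcal F$. Composing with $c$ gives a map of sheaves $\pi_0^{\mathbb A^1}(\mathcal F)\to\mathcal A$.

We compute the image of $h$ in $\mathcal A(S\times\mathbb A^1)=k[z]$. The fibre $\{o\}\times\mathbb A^1$ lies in $V_1$. There we may take $\ell=X_1$, which gives $\mu=1-sz$. So the image of $h$ is $-z$, which is nonconstant. ∎

### 3.2. Proof of Theorem A

**The criterion.** Choose coordinates on $\mathbb P^1$ so that the point of tangency is $s=0$. Remove from $B$ the image of $\Gamma\cap\{X_0=0\}$. Also remove the finitely many points other than $o$ over which $\Gamma\to B$ is not a closed immersion. Over the remaining open set $S$, the curve $\Gamma$ defines a cuspidal datum.

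The exceptional divisor of $X\times_BS$ lies over a curve in $S$, and its complement is $M$. By Lemmas 2.2 and 2.3, both inclusions
$$M\subset X\times_BS\subset X|_S$$
are isolated. By Proposition 3.2, $h$ gives a nonconstant section of $\pi_0^{\mathbb A^1}(X)$ over $S\times\mathbb A^1$.

**Existence.** We construct an example over the prime field, which is perfect, and then extend scalars. Take an elliptic curve $E$, and local coordinates $x,y$ at the origin $o$ of $E\times E$. Let $D$ be the irreducible curve with local equation $y^2=x^3$ at $o$.

Blow up closed points not lying over $o$ until the strict transform of $D$ is smooth away from $o$. The resulting surface $B$ is smooth, projective and non-uniruled. Let $\Gamma$ be the normalization of the strict transform, and let $s=y/x\colon\Gamma\to\mathbb P^1$.

Away from $o$, the map $\Gamma\to B$ is a closed immersion. Near $o$, the map $\Gamma\to B\times\mathbb P^1$ is the standard example. So it is a closed immersion satisfying the hypotheses. The curve $\Gamma$ has a rational point, so it stays connected after extending scalars.

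**The affine example.** Let $S=\{(1+x)(1+y)\ne0\}\subset\mathbb A^2$, with the standard cuspidal datum. Since $S\cong\mathbb G_m^2$, the sheaf $U\mapsto\mathrm{Hom}_k(U,S)$ is $\mathbb A^1$-invariant. Lemma 2.1 shows that $U\mapsto\mathrm{Hom}_S(U,M)$ is isolated in $U\mapsto\mathrm{Hom}_k(U,M)$. By Proposition 3.2, the rational threefold $M$ violates Morel's conjecture over $k$.

The curve $\Gamma$ is the common zero locus of $q=X_1^2-xX_0^2$ and $r=X_1^3-yX_0^3$. Inside the total space of $\mathcal O(-2)\oplus\mathcal O(-3)$ on $S\times\mathbb P^1$, put
$$\widetilde M=\{(a,b):aq+br=1\}.$$
This is a Zariski locally trivial $\mathbb A^1$-bundle over $M$. It is therefore a smooth rational fourfold that is $\mathbb A^1$-equivalent to $M$.

The open sets $\{q\neq0\}$ and $\{r\neq0\}$ of $S\times\mathbb P^1$ are affine. Hence the global functions $aq$ and $br$ on $\widetilde M$ have affine nonvanishing loci. They sum to $1$, so $\widetilde M$ is affine. ∎

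**Example 3.3.** Suppose $\operatorname{char}k\neq2,3$. Let $C_1$, $C_2$ and $\Gamma$ be the smooth projective curves with affine equations
$$x^3=u^6-1,\qquad y^2=u^6-1,\qquad s^6=u^6-1.$$
The map $(u,s)\mapsto((u,s^2),(u,s^3),s)$ embeds $\Gamma$ in $C_1\times C_2\times\mathbb P^1$. This is clear on the affine part. Near $u=\infty$ the three curves are étale over the $u$-line, and $\Gamma$ is the fibre product of the other two. Theorem A applies at $o=((1,0),(1,0))$. So the blow-up of $C_1\times C_2\times\mathbb P^1$ along this Fermat sextic violates Morel's conjecture.

## 4. Rationally connected varieties

We use two standard results.

**(V)** On a smooth projective separably rationally connected variety over an algebraically closed field, every point lies on a *very free* curve. This means a morphism from $\mathbb P^1$ that pulls the tangent bundle back to an ample bundle [K1, IV.3.9].

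**(H)** Let $\mathcal C\to V$ be a flat projective family of local complete intersection curves over a noetherian scheme. Let $J\subset\mathcal C$ be a closed subscheme that is finite and flat over $V$. Let $\mathcal X\to V$ be smooth and projective, with relative tangent bundle $\mathcal T$. Then the restriction map
$$\mathrm{Hom}_V(\mathcal C,\mathcal X)\to\mathrm{Hom}_V(J,\mathcal X)$$
is smooth at every point $f\colon\mathcal C_v\to\mathcal X_v$ with $H^1(\mathcal C_v,f^*\mathcal T\otimes I_{J_v})=0$. Indeed, this group contains the obstructions to infinitesimal lifting; see [K1, II.1.7].

In §§4.1–4.3, $A$, $\kappa$ and $X$ are as in Theorem B(1), with $n\ge1$. Write $\mathcal T$ for the tangent bundle of $X_\kappa$, and fix $x\in X(\kappa)$. We regard a tangent vector $v\in\mathcal T_x$ also as a morphism $\operatorname{Spec}\kappa[\xi]/(\xi^2)\to X_\kappa$.

### 4.1. A curve with a prescribed tangent vector

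**Lemma 4.1.** *For each $v\in\mathcal T_x$ there are a finite separable extension $\kappa'/\kappa$ and a $\kappa$-morphism $\varphi\colon\mathbb P^1_{\kappa'}\to X_\kappa$ such that $H^1(\varphi^*\mathcal T(-1))=0$ and $\varphi$ restricts to $v$ on $\operatorname{Spec}\kappa'[\xi]/(\xi^2)$.*

*Proof.* Consider the $\kappa$-scheme of morphisms $\varphi\colon\mathbb P^1\to X_\kappa$ with $\varphi(0)=x$ and $H^1(\varphi^*\mathcal T(-2))=0$. By (H), the map $\varphi\mapsto\varphi'(0)$ from this scheme to the affine space $\mathcal T_x$ is smooth. Its image is therefore open.

The image is stable under scaling, since we may rescale $\xi$. It contains $0$: over $\bar\kappa$, precompose a very free curve through $x$ with $\xi\mapsto\xi^2$. So the image is all of $\mathcal T_x$.

The fibre over $v$ is thus smooth and nonempty, so it has a point over a finite separable extension. Finally, the vanishing of $H^1(\varphi^*\mathcal T(-2))$ implies that of $H^1(\varphi^*\mathcal T(-1))$. ∎

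### 4.2. The doubled comb

The next proposition removes the field extension.

**Proposition 4.2.** *Let $v\in\mathcal T_x$. There are an étale morphism $(\pi,t)\colon N\to X\times\mathbb A^1$, a point $\nu\in N(\kappa)$ over $(x,0)$, and an $A$-morphism $\Phi\colon N\times\mathbb A^1\to X$ with the following properties.*

1. *$\Phi(-,0)=\pi$.*
2. *$\Phi(\nu,1)=x$, and the differential of $\Phi(-,1)\colon N_\kappa\to X_\kappa$ at $\nu$ is*
$$\mathcal T_x\oplus\kappa\,\partial_t\to\mathcal T_x,\qquad(u,\,c\,\partial_t)\mapsto u+cv .$$

*Proof.* Choose $\kappa'$ and $\varphi$ as in Lemma 4.1. Using a nonzero primitive element, write $\kappa'=\kappa[w]/(Q)$, with $Q(0)=1$ and $d=\deg Q\geq1$. Lift $Q$ to a polynomial over $A$ of degree $d$ with constant term $1$, again denoted $Q$. Put $\mathbf Q=w_0^d\,Q(w_2/w_0)$.

**Step 1: a family of curves.** Use coordinates $[w_0:w_1:w_2]$, $[\xi_0:\xi_1]$ and $t$ on $\mathbb P^2\times\mathbb P^1\times\mathbb A^1_A$. Define a closed subscheme $\mathcal C$ by
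$$w_1^2=t\,w_0w_2,\qquad \xi_1\mathbf Q=\xi_0\,w_1w_0^{d-1}. \tag{4.1}$$
Write $w=w_2/w_0$ and $\xi=\xi_1/\xi_0$.

Over each point of $\mathbb A^1_A$, the first equation defines a conic on which $\mathbf Q$ has finitely many zeros. Away from those zeros, the second equation determines $[\xi_0:\xi_1]$. So all fibres of $\mathcal C\to\mathbb A^1_A$ are curves. Thus $\mathcal C$ is a relative local complete intersection, and in particular it is flat over $\mathbb A^1_A$.

Define a morphism $\rho\colon\mathbb A^2_A\to\mathcal C$ over $\mathbb A^1_A$ by
$$\rho(t,z)=\big([1:tz:tz^2],\ [Q(tz^2):tz],\ t\big). \tag{4.2}$$
It is everywhere defined because $Q(tz^2)\equiv1\pmod{tz}$, and it satisfies (4.1). Put
$$e(t)=\rho(t,0)=([1:0:0],[1:0],t).$$
Then $e$ is a section of $\mathcal C$, and $\rho(0,z)=e(0)$ for all $z$.

**Step 2: a map from the special fibre.** Let $C$ be the fibre of $\mathcal C$ over the $\kappa$-point $t=0$, and let $e_0\in C(\kappa)$ be the point given by $e$. The subscheme $C_1=\{w_1=0\}$ of $C$ is the comb
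$$C_1=\{\xi_1\mathbf Q=0\}=H\cup T\subset\mathbb P^1_w\times\mathbb P^1_\xi .$$
Its handle is $H=\{\xi_1=0\}\cong\mathbb P^1_\kappa$, and its teeth are $T=\{\mathbf Q=0\}\cong\mathbb P^1_{\kappa'}$. On the surface defined by the second equation of (4.1), $w_1$ is a nonzerodivisor, and $C=2C_1$ as Cartier divisors.

Consider the closed subschemes $H_2=\{\xi_1^2=0\}$ and $T_2=\{\mathbf Q^2=0\}$ of $C$. On $C$ we have $\xi_1^2\mathbf Q^2=0$. So $C=H_2$ away from $T$, and $C=T_2$ away from $H$. The intersection $H\cap T$ lies in the chart $w_0\xi_0\neq0$. In this chart $C$ is the spectrum of
$$\frac{\kappa[w,\xi]}{(\xi^2Q^2)}=\frac{\kappa[w,\xi]}{(\xi^2)}\times_{\kappa[w,\xi]/(\xi^2,Q^2)}\frac{\kappa[w,\xi]}{(Q^2)} .$$
Hence morphisms on $H_2$ and $T_2$ that agree on $H_2\cap T_2$ glue to a morphism on $C$.

The coordinate $w_0$ is invertible on $T_2$, so $T_2$ is a scheme over $\kappa[w]/(Q^2)$. By separability, the surjection $\kappa[w]/(Q^2)\to\kappa'$ has a $\kappa$-algebra section. This makes $T_2$ a $\kappa'$-scheme. Now consider
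$$H_2\xrightarrow{\ \xi\ }\operatorname{Spec}\kappa[\xi]/(\xi^2)\xrightarrow{\ v\ }X_\kappa,\qquad T_2\xrightarrow{\ \xi\ }\mathbb P^1_{\kappa'}\xrightarrow{\ \varphi\ }X_\kappa .$$
These agree on $H_2\cap T_2$ by the choice of $\varphi$. They glue to a morphism $f_0\colon C\to X_\kappa$. It contracts $H$ to $x$ and restricts to $\varphi$ on $T$.

**Step 3: the map is unobstructed.** Let $I\subset\mathcal O_C$ be the ideal of $e_0$. Write $\mathcal O(-1,0)$ for the pullback of $\mathcal O_{\mathbb P^2}(-1)$.

Since $C=2C_1$, the ideal of $C_1$ in $C$ is isomorphic to $\mathcal O_{C_1}(-1,0)$. The point $e_0$ is the Cartier divisor $\{w_2=0\}$ on $C_1$. So there is an exact sequence
$$0\to\mathcal O_{C_1}(-1,0)\to I\to\mathcal O_{C_1}(-1,0)\to0 .$$
Put $\mathcal E=f_0^*\mathcal T\otimes\mathcal O_{C_1}(-1,0)$. The bundle $\mathcal O(-1,0)$ is trivial on $T$ and has degree $-1$ on $H$. Restriction to $H$ therefore gives an exact sequence
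$$0\to\varphi^*\mathcal T(-1)\to\mathcal E\to\mathcal T_x\otimes\mathcal O_H(-1)\to0 .$$
Both outer terms have vanishing $H^1$. Hence $H^1(\mathcal E)=0$, and so $H^1(C,f_0^*\mathcal T\otimes I)=0$.

By (H), evaluation along $e$,
$$\mathrm{Hom}_{\mathbb A^1_A}(\mathcal C,X\times\mathbb A^1)\to X\times\mathbb A^1,$$
is smooth at the $\kappa$-point $[f_0]$. It therefore has a section through $[f_0]$ over an étale neighbourhood $(N,\nu)$ of $(x,0)$ with residue field $\kappa$. Write $(\pi,t)$ for the structure map of $N$. The section is a morphism
$$f\colon\mathcal C\times_{\mathbb A^1_A}N\to X$$
that equals $f_0$ over $\nu$ and equals $\pi$ along $e$. Define
$$\Phi(p,z)=f\big(\rho(t(p),z),\,p\big).$$

**Step 4: the differential.** Property (1) holds because $\rho(t,0)=e(t)$. On $\{t=0\}\subset N$ we have $\Phi(-,1)=\pi$, because $\rho(0,1)=e(0)$. This gives $\Phi(\nu,1)=x$ and shows that the differential is the identity on $\mathcal T_x$.

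It remains to compute the image of $\partial_t$. Pull $f$ back along the morphism $\operatorname{Spec}\kappa[t]/(t^2)\to N$ given by this tangent vector. Along it, $\pi$ is constant and equal to $x$.

Let $\psi$ be a local function on $X_\kappa$ vanishing at $x$. Near $e_0$ we have $f_0^*\psi=d\psi(v)\,\xi$. So in the local ring of $\mathcal C\otimes\kappa[t]/(t^2)$ at $e_0$,
$$f^*\psi=d\psi(v)\,\xi+t\beta$$
for some $\beta$.

For $z\in\{0,1\}$, the $\kappa[t]/(t^2)$-point $\rho(t,z)$ reduces to $e_0$. At this point $\xi=tz/Q(tz^2)=tz$. So $f^*\psi$ takes the value
$$t\big(z\,d\psi(v)+\beta(e_0)\big).$$
For $z=0$ the value is $0$, by property (1). Hence $\beta(e_0)=0$, and for $z=1$ the value is $t\,d\psi(v)$. Thus $\partial_t$ maps to $v$. ∎

### 4.3. Proof of Theorem B(1)

The case $n=0$ is trivial. Let $a,b\in X(A)$ reduce to $x$. Choose a basis $v_1,\dots,v_n$ of $\mathcal T_x$, and let $(N_i,\nu_i,\Phi_i)$ be given by Proposition 4.2 for $v_i$.

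We construct smooth $A$-schemes $P_i$, points $p_i\in P_i(\kappa)$, and morphisms $a_i\colon P_i\to X$ with $a_i(p_i)=x$. Start with $P_0=\operatorname{Spec}A$ and $a_0=a$. Using the map $a_{i-1}\times\mathrm{id}$, set
$$P_i=(P_{i-1}\times\mathbb A^1)\times_{X\times\mathbb A^1}N_i,\qquad p_i=((p_{i-1},0),\nu_i).$$
Let $a_i$ be the composite of $P_i\to N_i$ with $\Phi_i(-,1)$. By property (1), $\Phi_i$ gives a homotopy from the pullback of $a_{i-1}$ to $a_i$.

The scheme $P_n$ is étale over $\mathbb A^n_A$, with coordinates $t_1,\dots,t_n$. By property (2), the differential of $a_n$ on the closed fibre at $p_n$ sends $\partial_{t_i}$ to $v_i$. Both $P_n$ and $X$ are smooth over $A$, so $a_n$ is étale at $p_n$.

Since $A$ is henselian, $b=a_n\circ\tau$ for some $\tau\in P_n(A)$. Pulling the $n$ homotopies back along $\tau$ gives a chain from $a$ to $b$. ∎

### 4.4. Proof of Theorem B(2) and Corollary D

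We use the following result [BHS, Theorem 2], which refines [AM, Theorem 2.4.3].

**(F)** Let $X$ be proper over a perfect field $k$, and let $\kappa/k$ be finitely generated. Then the maps from $\mathcal S(X)(\kappa)=X(\kappa)/\mathrm R$ to $\mathcal S(\mathcal S(X))(\kappa)$ and to $\pi_0^{\mathbb A^1}(X)(\kappa)$ are bijective.

*Proof of Theorem B(2).* Put $A=\mathcal O^h_{U,u}$ and $\kappa=k(u)$. Since $k$ is perfect, $\kappa/k$ is separably generated. So Hensel's lemma gives a $k$-algebra section $\kappa\to A$. By part (1), every point of $X(A)$ is chain homotopic to the image of its reduction under this section. Hence reduction is a bijection
$$\mathcal S(X)(A)=X(A)/\!\sim\ \xrightarrow{\ \cong\ }\ X(\kappa)/\!\sim\ =\mathcal S(X)(\kappa). \tag{4.3}$$

Consider the commutative square
$$\begin{array}{ccc}\mathcal S(X)(A)&\longrightarrow&\mathcal S(\mathcal S(X))(A)\\ \downarrow&&\downarrow\\ \mathcal S(X)(\kappa)&\longrightarrow&\mathcal S(\mathcal S(X))(\kappa).\end{array}$$
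The vertical maps are defined because $\operatorname{Spec}\kappa$ is essentially smooth over $k$. The left map is bijective by (4.3), and the bottom map is bijective by (F). So the top map is injective.

This holds on all stalks, so $\mathcal S(X)\to\mathcal S(\mathcal S(X))$ is a monomorphism. In other words, homotopic sections of $\mathcal S(X)$ are equal. Any section over $U\times\mathbb A^1$ is homotopic to a constant one, by means of the multiplication $\mathbb A^1\times\mathbb A^1\to\mathbb A^1$. Therefore $\mathcal S(X)$ is $\mathbb A^1$-invariant.

It follows that $X\to\mathcal S(X)$ factors through $\pi_0^{\mathbb A^1}(X)$. This gives a left inverse to the epimorphism $\mathcal S(X)\to\pi_0^{\mathbb A^1}(X)$, which is therefore an isomorphism. The formula for the stalks is (4.3). ∎

*Proof of Corollary D.* Let $\kappa$ be the function field of $X\times X$. By (F), $X(\kappa)/\mathrm R$ is a point. So the two projections are R-equivalent, and $X$ is geometrically rationally chain connected. In characteristic zero this implies that $X$ is separably rationally connected [K1, IV.3.10]. Theorem B(2) gives $\mathcal S(X)=\pi_0^{\mathbb A^1}(X)=*$. ∎

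## 5. Proof of Theorem C

In characteristic zero, rational connectedness of smooth projective varieties is a birational invariant, and it is equivalent to separable rational connectedness. So (1) implies (2) by Theorem B.

A birational morphism of smooth projective varieties over a field of characteristic zero induces a bijection on R-equivalence classes [CTS, Proposition 10]. So (1) implies (3) by the formula for the stalks in Theorem B.

Now suppose that $Y$ is not rationally connected, and let $n=\dim Y\ge4$. We show that (2) and (3) both fail.

**Step 1: a cuspidal datum inside $Y$.** The base of the maximal rationally connected fibration of $Y$ has positive dimension. It is non-uniruled by [GHS, Corollary 1.4]. After replacing $Y$ by a smooth projective model, we obtain a surjective morphism $p\colon Y\to Z$, with $Z$ smooth, projective, non-uniruled and of positive dimension.

Since $k$ is uncountable of characteristic zero, there is a point $o\in Y(k)$ at which $p$ is smooth and such that $p(o)$ lies in no $Z_d$. Choose a regular function $t$ on an open neighbourhood $Z^\circ$ of $p(o)$ that vanishes at $p(o)$ with nonzero differential. Let $\Delta\subset Z$ be the closure of $\{t=0\}$.

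Complete the pullback of $t$ to a system of local coordinates
$$t,\ x,\ y,\ u_1,\dots,u_{n-3}$$
at $o$. Choose an affine neighbourhood $\Omega\subset p^{-1}(Z^\circ)$ of $o$ on which they define an étale map to $\mathbb A^n$, with $o$ the only preimage of the origin. Put $u_0=t-y^2+x^3$ and
$$S=\{u_0=u_1=\dots=u_{n-3}=0\}\subset\Omega .$$

Shrink $\Omega$ so that $S$ is connected and $\Omega$ is a closed subscheme of a torus. For the second condition, choose algebra generators of $\mathcal O(\Omega)$ that do not vanish at $o$, and invert them.

The map $(x,y)\colon S\to\mathbb A^2$ is étale, so $S$ carries the standard cuspidal datum $\Gamma$. We use the notation $M$, $h$, $\mathcal P$, $\theta$ of §3.1. The image of $\Gamma$ in $S$ is the curve
$$D=\{y^2=x^3\}=S\cap p^{-1}(\Delta).$$

**Step 2: two birational modifications.** Blow up the closure of $S$ and resolve singularities outside the preimage of $\Omega$. This gives a smooth projective variety $Y'$ and a birational morphism $\beta\colon Y'\to Y$ with $\beta^{-1}(\Omega)=\mathrm{Bl}_S\Omega$.

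We have $\beta^{-1}(S)=S\times\mathbb P^{n-3}$, with coordinates $X_0,\dots,X_{n-3}$ corresponding to the $u_i$. Here $n-3\ge1$. Let $\mathcal L$ be the ideal sheaf of the closure of this divisor. It is a line bundle on $Y'$ that restricts to $\mathcal O(1)$ on $S\times\mathbb P^{n-3}$.

Let $\Lambda\subset S\times\mathbb P^{n-3}$ be the image of
$$\{X_1=sX_0\}\subset\Gamma\times\mathbb P^{n-3}.$$
It is closed because $\Gamma\to S$ is finite, and it lies over $\Delta$. Therefore
$$W=\Lambda\ \cup\ \big((p\beta)^{-1}(\Delta)\setminus\beta^{-1}(\Omega)\big)$$
is a closed subset of $Y'$ lying over $\Delta$.

By Hironaka's theorem, there are a smooth projective variety $X$ and a birational morphism $X\to Y'$ that is an isomorphism over $Y'\setminus W$ and under which the preimage of $W$ is a divisor.

**Step 3: a chain of isolated subsheaves.** Since $o\in S$, the image $p(S)$ lies in no $Z_d$. By Lemma 2.3, $X\times_ZS$ is isolated in $X|_S$. The preimage of $W$ in $X\times_ZS$ is locally principal and lies over $D$. So by Lemma 2.2,
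$$\mathcal F'=(Y'\setminus W)\times_ZS$$
is isolated in $X\times_ZS$.

A section of $\mathcal F'$ over $U\in\mathrm{Sm}_S$ is a $Z$-morphism $f\colon U\to Y'\setminus W$. Let $f_\Gamma$ be its composite with $U_\Gamma\to U$. The image of $f_\Gamma$ lies over $\Delta$ and misses $W$, so it is contained in $\beta^{-1}(\Omega)$. Thus $f\mapsto\beta f_\Gamma$ is a map from $\mathcal F'$ to the sheaf
$$\mathcal G(U)=\mathrm{Hom}_k(U_\Gamma,\Omega).$$
This sheaf is $\mathbb A^1$-invariant, because $U_\Gamma$ is reduced and $\Omega$ embeds in a torus.

Let $\mathcal F\subset\mathcal F'$ be the fibre over the section $\Gamma\to S\subset\Omega$ of $\mathcal G$. By Lemma 2.1, $\mathcal F$ is isolated in $\mathcal F'$, and hence in $X|_S$.

**Step 4: factoring $\theta$ through $\mathcal F$.** For $f\in\mathcal F(U)$, the map $f_\Gamma$ lifts to a $\Gamma$-morphism
$$U_\Gamma\to\Gamma\times_\Omega\mathrm{Bl}_S\Omega=\Gamma\times\mathbb P^{n-3}.$$
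Its image avoids $\{X_1=sX_0\}$, because $f$ avoids $\Lambda$. So $X_1-sX_0$ trivializes $f_\Gamma^*\mathcal L$. This defines a map
$$\mathcal F\to\mathcal P,\qquad f\mapsto(f^*\mathcal L,\ X_1-sX_0).$$

Embed $S\times\mathbb P^1$ in $S\times\mathbb P^{n-3}$ using the first two coordinates. It meets $W$ exactly in $\Gamma$. So the inclusion $M\subset Y'\setminus W$ defines a map $M\to\mathcal F$. The composite $M\to\mathcal F\to\mathcal P$ is $\theta$.

By Proposition 3.2 and Step 3, the image $h_X$ of $h$ in $\pi_0^{\mathbb A^1}(X)(S\times\mathbb A^1)$ is nonconstant. So $X$ violates Morel's conjecture, and (2) fails.

Finally, $M\to Y'|_S$ factors through the $S$-scheme $S\times\mathbb P^1$, whose sheaf of $\mathbb A^1$-connected components over $S$ is a point. So the image of $h_X$ in $\pi_0^{\mathbb A^1}(Y')$ is constant. Hence $\pi_0^{\mathbb A^1}(X)\to\pi_0^{\mathbb A^1}(Y')$ is not injective, and (3) fails. ∎

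**Remaining questions.** The arguments above do not decide whether Theorem C holds in dimension three, whether a smooth affine threefold can violate Morel's conjecture, or whether perfectness is needed in Theorem B(2).
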